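# Irreducibility of Alexander polynomials of random 2-bridge knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prompted by the work of Dunfield and Tiozzo on the location of the roots of Alexander polynomials of random 3-braids, we study the arithmetic of such roots. We show that when the plat closure of a random 3-braid is a knot, its Alexander polynomial is irreducible with high probability. In particular, almost every 2-bridge knot has irreducible Alexander polynomial. This follows from a general theorem about coefficients of random products in $\mathrm{SL}_2(\mathbb Z[t^{\pm1}])$. The same theorem gives the irreducibility of characteristic polynomials of random tridiagonal matrices, which Bary-Soroker, Garzoni and Sodin proved under the Riemann hypothesis for Dedekind zeta functions. Our results are unconditional. The proof combines a positive Lyapunov exponent, which traps many roots in exponentially small discs, with the positivity of logarithmic energy.

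**Contents.** 1. Introduction · 2. Background · 3. Reducible members of a pencil · 4. Isolated roots · 5. Irreducibility of matrix coefficients · 6. Knots, tridiagonal matrices and Burau matrices

## 1. Introduction

Dunfield and Tiozzo found in [DT] that the roots of the Alexander polynomial of a long random 3-braid are highly organized. They related the position of these roots to the Lyapunov exponent of a random product of matrices depending on $t$. The roots are algebraic numbers, and the first arithmetic question about them is whether they are all Galois conjugate. Here we use the Lyapunov exponent to answer this question when the braid is closed as a plat. Our method does not reach the ordinary braid closure studied in [DT]; see Section 1.3. The terms used below are defined in Section 2.

For $w$ in the braid group $\mathrm{Br}_3$, let $K(w)$ be its plat closure. The knots arising this way are the 2-bridge knots and the unknot. We say an event holds *with overwhelming probability* if it fails with probability $O(\exp(-n^c))$ for some $c>0$.

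**Theorem 1.1.** *Let $w_n$ be the random walk driven by a finitely supported measure whose support generates the group $\mathrm{Br}_3$. With overwhelming probability, if $K(w_n)$ is a knot, then its Alexander polynomial is irreducible.*

The probability that $K(w_n)$ is a knot tends to $2/3$. The theorem covers the positive walk on $\{\sigma_1,\sigma_2\}$ from [DT], as well as the simple random walk on $\mathrm{Br}_3$. It also covers the count by crossing number, for which the genus and signature have been studied in [CLMR, B+].

**Corollary 1.2.** *Among the 2-bridge knots with crossing number $n$, all but a proportion $O(\exp(-n^c))$ have irreducible Alexander polynomial. Such a knot is not topologically concordant to any knot of smaller genus.*

### 1.1. Coefficients of random matrix products

Set $\Lambda=\mathbb Z[t^{\pm1}]$. In Section 2.2 we call a measure $\mu$ on $\mathrm{SL}_2(\Lambda)$ *admissible* if it has an exponential moment and is suitably nondegenerate. For such a measure, there is only a finite set $\mathcal E$ of parameters $t$ at which its support generates a virtually solvable group. Our general result is:

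**Theorem 1.3.** *Let $g_1,g_2,\dots$ be independent with admissible law $\mu$. Fix a unimodular row $\eta$ and a unimodular column $\xi$ in $\Lambda^2$, and put $P_n=\eta\, g_1\cdots g_n\,\xi$. With overwhelming probability $P_n\neq0$, and either $P_n$ has a root of height greater than $n^{1/10}$, or the roots of $P_n$ outside $\mathcal E$ are simple and form exactly one Galois orbit.*

In each of our applications, roots of large height are easily excluded. One application is to the one-dimensional Anderson model.

**Theorem 1.4.** *Let $v_1,v_2,\dots$ be independent copies of a nonconstant integer-valued random variable with $\mathbb E|v_1|^s<\infty$ for some $s>0$. Let $J_n$ be the tridiagonal matrix with diagonal $v_1,\dots,v_n$ and with all entries next to the diagonal equal to $1$. With overwhelming probability, $\det(t-J_n)$ is irreducible over $\mathbb Q$.*

This includes fair coin tosses $v_i\in\{0,1\}$. We also show in Theorem 6.2 that the entries of the Burau matrix of a random positive 3-braid are irreducible up to cyclotomic factors.

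The closest earlier work is by Bary-Soroker, Garzoni and Sodin [BGS]. Assuming the Riemann hypothesis for Dedekind zeta functions, they prove irreducibility for such tridiagonal matrices, and also show that the Galois group contains the alternating group. They follow the method of Breuillard and Varjú [BV], which counts roots modulo large primes. The unconditional theorems of [BKK] for polynomials with independent coefficients, and of Eberhard [Ebe] for full matrices, instead use equidistribution modulo several small primes. We know of no earlier result, even a conditional one, in the direction of Theorem 1.1.

### 1.2. Isolated roots and resultants

The proof compares the polynomials $P_j$ obtained by changing only the last few matrices in the product. It rests on two facts.

First, about $n$ of the roots are isolated and move by only $e^{-cn}$ under such a change (Proposition 4.1). This is a form of Anderson localization; compare [CKM, Bou] in the self-adjoint case. Second, the $P_j$ lie in a pencil, and this makes their pairwise resultants unusually small (Lemma 3.2).

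A factor of $P_j$ selects a subset of the isolated roots. Through the logarithmic energy, the subset becomes a long vector in a Euclidean space of dimension at most $n$. Small resultants make the vectors for different $j$ nearly orthogonal. So only polynomially many $P_j$ can factor (Theorem 3.1), while there are far more ways to choose the last few matrices.

This is an arithmetic counterpart of the classical bounds on the number of reducible curves in a pencil; see [Vis]. The energy pairing is the one used in [FRL]. Counting algebraic points by their angles goes back to Mumford [Mum], and the linear algebra is the usual rank bound for nearly diagonal matrices [Alo]. Factors of small degree are excluded by counting, as in [Kon].

### 1.3. Further open questions

For the braid closure, the Alexander polynomial involves the trace of the Burau matrix. Changing the last few letters then moves it in a linear system larger than a pencil, and Lemma 3.2 fails. We expect irreducibility up to cyclotomic factors in that case too, but do not prove it. We also do not determine the Galois groups, and our error term is weaker than the exponential one obtained conditionally in [BGS].

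## 2. Background

The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on the measure and on $\eta$ and $\xi$. Matrix norms are operator norms.

### 2.1. Sizes, heights and resultants

Roots of elements of $\Lambda$ are taken in $\mathbb C^\times$ and counted with multiplicity. To define degrees and resultants, we first multiply by a power of $t$ to get a polynomial with nonzero constant term. A vector in $\Lambda^2$ is *unimodular* if its entries generate the unit ideal.

For $f=\sum c_it^i$, put $\operatorname{size}(f)=\log\sum|c_i|e^{|i|}$. For a vector or matrix, we also sum over the entries inside the logarithm. Size is subadditive under products. If $f\ne0$ and $\mathsf M$ is the Mahler measure, then
$$\deg f\le2\operatorname{size}(f),\qquad \log\mathsf M(f)\le\log\sum|c_i|\le\operatorname{size}(f).$$
The *height* of an algebraic number with primitive minimal polynomial $A$ is $\log\mathsf M(A)/\deg A$.

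For each prime $p$, fix an extension of $|\cdot|_p$ to $\overline{\mathbb Q}\subset\mathbb C$, and set
$$\lambda_p(\alpha,\beta)=-\log\frac{|\alpha-\beta|_p}{\max(1,|\alpha|_p)\max(1,|\beta|_p)}\ \ge 0 .$$
The fraction is an ultrametric. Suppose $A$ and $B$ are coprime primitive polynomials with leading coefficients $a,b$ and roots $\alpha,\beta$. Gauss's lemma gives
$$\log|\operatorname{Res}(A,B)|=\deg B\log|a|+\deg A\log|b|+\sum_{\alpha,\beta}\log|\alpha-\beta|=\sum_p\sum_{\alpha,\beta}\lambda_p(\alpha,\beta).\tag{2.1}$$

### 2.2. Admissible measures

A subgroup of $\mathrm{SL}_2(\mathbb C)$ is *non-elementary* if it is unbounded and has no finite orbit in $\mathbb P^1(\mathbb C)$. Such a group is Zariski dense and contains a nonabelian free group. Any semigroup that generates it is also unbounded and Zariski dense.

Given a probability measure $\mu$ on $\mathrm{SL}_2(\Lambda)$, let $\Gamma$ and $\Gamma^+$ be the group and semigroup generated by its support. We write $\Gamma(t)$ for the specialization at $t$.

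**Definition 2.1.** The measure $\mu$ is *admissible* if:

1. $\Gamma$ is finitely generated, and $\int e^{s\operatorname{size}(g)}\,d\mu(g)<\infty$ for some $s>0$.
2. There are $t_0\in\mathbb C^\times$ and $R\in\Gamma^+$ such that $\Gamma(t_0)$ is non-elementary, $\operatorname{tr}R(t_0)\in(-2,2)$, and $(\operatorname{tr}R)'(t_0)\neq0$.

Let $\mathcal E$ be the set of $t\in\mathbb C^\times$ for which $\Gamma(t)$ is virtually solvable. A virtually solvable subgroup of $\mathrm{SL}_2(\mathbb C)$ either preserves a set of one or two points of $\mathbb P^1$, or is finite of exponent dividing $120$. So it satisfies the law $[[a^{120},b^{120}],[c^{120},d^{120}]]=1$. Some four elements of $\Gamma$ violate this law at $t_0$, and hence at all but finitely many $t$. Thus $\mathcal E$ is finite.

We use Breuillard's uniform Tits alternative [Bre]. It gives an absolute constant $N_0$ with the following property. If a finite symmetric set $S\subset\mathrm{GL}_2(\mathbb C)$ contains $1$ and generates a group that is not virtually solvable, then $S^{N_0}$ contains a basis of a free group of rank two. The next lemma is a standard consequence; see [BB] for much more general statements.

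**Lemma 2.2.** *Let $\mu$ be admissible. For all $\alpha\in\mathbb C^\times\setminus\mathcal E$, all $x,y\in\mathbb P^1(\mathbb C)$ and all $m$,*
$$\mathbb P\big((g_1\cdots g_m)(\alpha)\,x=y\big)\le Ce^{-cm}.$$

*Proof.* Fix a finite subset $S$ of the support that generates $\Gamma$. Let $\Gamma(\alpha)$ act on $\ell^2(\mathbb P^1)$, and let $a,b$ be free generators given by words of length at most $N_0$ in $S^{\pm1}$. Point stabilizers in $\langle a,b\rangle$ are solvable, hence amenable. By Kesten's theorem [Kes], the average of $a^{\pm1},b^{\pm1}$ has norm at most $\sqrt3/2$.

So any unit vector is moved a distance at least $1/2$ by $a$ or $b$, and hence at least $1/(2N_0)$ by some element of $S$. It follows that $\mu'=\frac12(\delta_1+\mu)$ acts with norm at most $1-c$, uniformly in $\alpha$. Finally, $\mu^{*m}\le(2m+1)\,\mu'^{*2m}$. ∎

### 2.3. Plat closures

The *plat closure* $K(w)$ is formed by adding a trivial fourth strand to $w\in\mathrm{Br}_3$, and capping off the pairs of strands $1,2$ and $3,4$ at both ends. The reduced Burau representation is
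$$B_t(\sigma_1)=\begin{pmatrix}-t&1\\0&1\end{pmatrix},\qquad B_t(\sigma_2)=\begin{pmatrix}1&0\\t&-t\end{pmatrix}.$$
We recall the following from [BZ, Chapter 12], ignoring mirror images.

If the first column of $B_{-1}(w)$ is $(q,p)$, then $K(w)$ is the 2-bridge link with fraction $p/q$. It depends only on $p$ and on $q$ modulo $p$, and it is a knot exactly when $p$ is odd. Suppose that
$$p/q=2a_1-1/\big(2a_2-\cdots-1/(2a_{2g})\big)$$
with all $a_i$ nonzero integers. Then the knot has genus $g$, and it has a Seifert matrix $V$ with $a_1,\dots,a_{2g}$ on the diagonal, ones just above the diagonal, and zeros elsewhere.

Write $\bar w$ for the image of $B_{-1}(w)$ in $\mathrm{PSL}_2(\mathbb Z)$, and put $\Omega=\sigma_1\sigma_2\sigma_1$. The level two congruence subgroup $\mathbb F$ is normal with quotient $\mathrm{Sym}_3$, and is freely generated by $x=\bar\sigma_1^2$ and $y=\bar\sigma_2^2$. Define $\varphi\colon\mathbb F\to\mathrm{SL}_2(\Lambda)$ by
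$$\varphi(x)=\begin{pmatrix}1&1-t\\0&1\end{pmatrix},\qquad \varphi(y)=\begin{pmatrix}1&0\\t^{-1}-1&1\end{pmatrix}.$$

**Lemma 2.3.** *If $K(w)$ is a knot, then $\bar w=\gamma v\gamma'$ with $v\in\mathbb F$, $\gamma\in\{\bar\Omega,\bar\sigma_1\bar\Omega\}$ and $\gamma'\in\{1,\bar\sigma_1\}$, and its Alexander polynomial is $\varphi(v)_{11}$. If all exponents in the reduced word for $v$ have absolute value at most $a$, then every root has height at most $2\log(3\cdot a!)$.*

*Proof.* The four products $\gamma\gamma'$ represent the four elements of $\mathrm{SL}_2(\mathbb Z/2)$ with odd lower left entry. This gives the decomposition. Write
$$v=y^{a_0}x^{a_1}y^{a_2}\cdots y^{a_{2g}}x^{a_{2g+1}}\qquad\text{with } a_1,\dots,a_{2g}\ne0 .$$
The first column of $x^{a_1}\cdots y^{a_{2g}}$ gives the continued fraction above. The remaining factors of $\bar w$ do not change the knot it describes.

Put $s=t^{1/2}$ and $z=s^{-1}-s$. After conjugation by a diagonal matrix, the nonzero off-diagonal entries of $\varphi(x)$ and $\varphi(y)$ both become $z$. Hence $\varphi(v)_{11}=D_{2g}$, where $D_{-1}=0$, $D_0=1$ and $D_i=a_izD_{i-1}+D_{i-2}$. The same recurrence computes $\det(s^{-1}V-sV^T)$, which is the Alexander polynomial.

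At a root, $z$ is an eigenvalue of a matrix whose $i$-th row has at most two nonzero entries, each equal to $\pm1/a_i$. So $a!\,z$ is an algebraic integer, and all conjugates of $z$ have modulus at most $2$. Since $s^2+zs=1$, the number $a!\,s$ is an algebraic integer, and all conjugates of $s$ have modulus less than $3$. ∎

## 3. Reducible members of a pencil

This section involves no randomness. Its main result is:

**Theorem 3.1.** *Let $(F,G)\in\Lambda^2$ be unimodular, let $(a_j,b_j)\in\Lambda^2$ be finitely many pairwise non-proportional vectors, and suppose that each $P_j=a_jF+b_jG$ is nonzero. Let $m,\ell,h,k,T\ge1$ and $d_0>4\ell$. Write $Q_j$ for the product, with multiplicity, of the primitive irreducible factors of $P_j$ of degree at least $d_0$. Assume:*

1. *$\operatorname{size}(P_j)\le m$ and $\operatorname{size}(a_j,b_j)\le\ell$, and all roots of $P_j$ have height at most $h$.*
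2. *For some $r\ge e^{-m}$, there are $k$ disjoint discs of radius $4e^Tr$, each containing exactly one root of every $Q_j$, and that root is within $r$ of the center.*
3. *$\sqrt k\,T\ge10^3h\ell m$ and $d_0kT\ge10^3h\ell m^2$.*

*Then at most $10^5m^{11}$ of the $Q_j$ are reducible.*

We keep these hypotheses throughout the section. Note that $\deg Q_j\le2m$ and $\log\mathsf M(Q_j)\le m$. For polynomials $A,B$ without common roots, let
$$I(A,B)=\sum_p\ \sum_{|\alpha|_p=|\beta|_p=1}\lambda_p(\alpha,\beta),$$
where $\alpha$ and $\beta$ run over their roots. This is the part of (2.1) that comes from $p$-adic units.

**Lemma 3.2.** *For $j\neq j'$, the polynomials $Q_j$ and $Q_{j'}$ are coprime, and every primitive divisor $A$ of $Q_j$ satisfies $I(A,Q_{j'})\le6h\ell\deg A$.*

*Proof.* Put $\omega=a_jb_{j'}-a_{j'}b_j$. This is nonzero, with size at most $2\ell$ and degree at most $4\ell$. We have
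$$b_{j'}P_j-b_jP_{j'}=\omega F,\qquad a_jP_{j'}-a_{j'}P_j=\omega G.$$
As $(F,G)$ is unimodular, $\omega$ lies in the ideal generated by $Q_j$ and $Q_{j'}$. Since $d_0>\deg\omega$, the polynomial $Q_j$ is coprime to $\omega$, and hence to $Q_{j'}$.

Let $\alpha$ be a root of $A$ with $|\alpha|_p=1$. The ideal membership gives $|\omega(\alpha)|_p\le|Q_{j'}(\alpha)|_p$, and so
$$\sum_\beta\lambda_p(\alpha,\beta)=-\log|Q_{j'}(\alpha)|_p\le-\log|\omega(\alpha)|_p .$$
Now $|\operatorname{Res}(A,\omega)|_p$ is the product over all roots $\alpha$ of $A$ of the numbers $|\omega(\alpha)|_p/\max(1,|\alpha|_p)^{\deg\omega}$, each of which is at most $1$. Summing over $\alpha$ and $p$, we get
$$I(A,Q_{j'})\le\log|\operatorname{Res}(A,\omega)|\le2\ell\deg A+4\ell\log\mathsf M(A)\le6h\ell\deg A.\qquad∎$$

Suppose now that Theorem 3.1 fails. For each reducible $Q_j$, choose an irreducible factor $A_j$ of least degree. This degree lies in $[d_0,m]$. After discarding some indices, we have $N\ge10^5m^{10}$ of them, and all the $A_j$ have the same degree $d$.

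Write $[A]$ for the counting measure on the roots of $A$, and put
$$\delta_j=[A_j]-\kappa_j[Q_j],\qquad \kappa_j=\frac d{\deg Q_j}\in\Big[\frac d{2m},\frac12\Big].$$
Each $\delta_j$ has total mass zero and total variation at most $2m$. Let $Z$ be the $N\times k$ matrix whose $(j,i)$ entry is the mass $\delta_j$ gives to the $i$-th disc. This entry is $1-\kappa_j$ if the disc contains a root of $A_j$, and $-\kappa_j$ otherwise.

**Lemma 3.3.** *There is a real symmetric $N\times N$ matrix $K$ such that $K-T\,ZZ^{\mathsf T}$ is positive semidefinite, $|K_{jj}|\le116m^5$, and $|K_{jj'}|\le24h\ell d$ for $j\ne j'$.*

*Proof.* Let $\alpha$ and $\beta$ be roots of $Q_j$ and $Q_{j'}$ with $j\neq j'$. Estimate all factors of the resultant by $|\alpha'-\beta'|\le2\max(1,|\alpha'|)\max(1,|\beta'|)$. This gives $1\le|\operatorname{Res}(Q_j,Q_{j'})|\le e^{7m^2}$. Leaving out the factor $|\alpha-\beta|$ in this estimate, and also using (2.1), we obtain
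$$|\alpha-\beta|\ge e^{-7m^2},\qquad \lambda_p(\alpha,\beta)\le7m^2.\tag{3.1}$$

*The complex place.* Form $\tilde\delta_j$ by spreading each atom of $\delta_j$ uniformly over the circle of radius $e^{-8m^2}$ around it. Set
$$K^\infty_{jj'}=-\iint\log|z-w|\,d\tilde\delta_j(z)\,d\tilde\delta_{j'}(w).$$
By (3.1) and the mean value property, the spreading has no effect on the entries with $j\ne j'$. The mutual energy of any two of the circles has absolute value at most $8m^2$, so $|K^\infty_{jj}|\le32m^4$.

Given real numbers $x_j$, let $\nu=\sum x_j\tilde\delta_j$, and let $u(z)=\int\log|z-w|\,d\nu(w)$. As $\nu$ has mass zero, Green's formula gives
$$\sum x_jx_{j'}K^\infty_{jj'}=\frac1{2\pi}\int_{\mathbb C}|\nabla u|^2 .$$
The circles concentric with the $i$-th disc and with radii between $2r$ and $2e^Tr$ miss the support of $\nu$. The flux of $\nabla u$ through each of them is $2\pi\sum_jx_jZ_{ji}$. By Cauchy–Schwarz, this annulus contributes at least $T(\sum_jx_jZ_{ji})^2$ to the right-hand side. The annuli are disjoint, so $K^\infty-T\,ZZ^{\mathsf T}$ is positive semidefinite.

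*The finite places.* Set
$$K^p_{jj'}=\sum_{|\alpha|_p\ne1,\ |\beta|_p\neq1}\delta_j(\alpha)\,\delta_{j'}(\beta)\,\min\big(\lambda_p(\alpha,\beta),7m^2\big),$$
where $\lambda_p(\alpha,\alpha)=\infty$. For each $s>0$, the condition $\lambda_p(\alpha,\beta)\ge s$ is an equivalence relation, so its indicator is a positive semidefinite kernel. Integrating over $0<s<7m^2$ shows that $K^p$ is positive semidefinite.

The entry $K^p_{jj}$ is at most $28m^4$. It vanishes unless $p$ divides the first or last coefficient of $Q_j$, which happens for at most $3m$ primes. Hence $K=K^\infty+\sum_pK^p$ has the first two required properties.

*The off-diagonal entries.* Let $j\ne j'$, and apply (2.1) bilinearly to $\delta_j$ and $\delta_{j'}$. The leading coefficients cancel because both measures have mass zero. The truncation in $K^p$ has no effect, by (3.1). Also $\lambda_p(\alpha,\beta)=0$ when exactly one of $\alpha,\beta$ is a $p$-adic unit. Therefore
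$$-K_{jj'}=I(A_j,A_{j'})-\kappa_{j'}I(A_j,Q_{j'})-\kappa_jI(Q_j,A_{j'})+\kappa_j\kappa_{j'}I(Q_j,Q_{j'}).$$
Since $\kappa_j\deg Q_j=d$, each of the four terms has absolute value at most $6h\ell d$ by Lemma 3.2. ∎

*Proof of Theorem 3.1.* By Lemma 3.3 and the lower bound on $N$, the Hilbert–Schmidt norm of $K$ is at most
$$24h\ell dN+116m^5\sqrt N\le25h\ell dN .$$
This norm is monotone on positive semidefinite matrices. So $\|ZZ^{\mathsf T}\|_{\mathrm{HS}}\le N\Theta$, where $\Theta=25h\ell d/T$.

Let $s_j$ be the number of discs containing a root of $A_j$. As $ZZ^{\mathsf T}$ has rank at most $k$, we have
$$\tfrac14\sum_js_j\le\operatorname{tr}(ZZ^{\mathsf T})\le\sqrt k\,N\Theta .$$
Applying $Z$ to the vector $(1,\dots,1)$ gives
$$\sum_j(s_j-\kappa_jk)^2\le k\|Z\|^2\le kN\Theta .$$
Averaging over $j$ and combining these,
$$\frac{dk}{2m}\le\frac1N\sum_j\kappa_jk\le4\sqrt k\,\Theta+\sqrt{k\Theta}.$$
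Equivalently,
$$1\le\frac{200\,h\ell m}{\sqrt k\,T}+10\sqrt{\frac{h\ell m^2}{dkT}} .$$
By hypothesis (3), the right side is less than $0.6$, a contradiction. ∎

## 4. Isolated roots

Let $\mu$ be admissible, and let $P_n$ be as in Theorem 1.3. Split the word $g_1\cdots g_n$ into its first $\lfloor n^{1/10}\rfloor$ letters, its last $\lfloor n^{1/10}\rfloor$ letters, and the remaining *core*. The goal of this section is to supply hypothesis (2) of Theorem 3.1.

**Proposition 4.1.** *There is $c_0>0$ with the following property. One can choose $k=\lceil n^{0.97}\rceil$ points $z_i$, depending only on the letters of the core, so that with overwhelming probability:*

1. *the discs $|t-z_i|\le e^{-\sqrt n}$ are disjoint and lie in $\mathbb C^\times\setminus\mathcal E$;*
2. *each disc contains exactly one root of $P_n$, and this root is within $e^{-c_0n}$ of $z_i$.*

We will produce these roots from short subwords whose product nearly vanishes at some parameter.

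### 4.1. Estimates at a fixed parameter

We use Furstenberg's theorem in the following form [BQ, Chapter 4]. For a random walk $X_m$ on $\mathrm{SL}_2(\mathbb C)$ with finite first moment that generates a non-elementary group, $\frac1m\mathbb E\log\|X_m\omega\|$ converges to a positive limit, uniformly in the unit vector $\omega$. Parts (a) and (b) below are standard consequences, going back to Le Page and Guivarc'h. We include proofs because we need uniformity in the parameter.

**Lemma 4.2.** *There is a closed disc $U\subset\mathbb C^\times\setminus\mathcal E$ centered at $t_0$ with the following properties. Let $z\in U$, let $H\ge C$, let $X=g_1\cdots g_m$, and let $\zeta$ and $\omega$ be a unit row and a unit column.*

*(a) $\|X(z)\|\ge e^{cm}$, except with probability $Ce^{-cm}$.*

*(b) $|\zeta X(z)\omega|\ge\|X(z)\|/H$, except with probability $CH^{-c}+Ce^{-cm}$.*

*(c) $\|X(t)-X(z)\|\le H|t-z|\,\|X(z)\|$ for all $|t-z|\le1/H$, except with probability $Cm^2H^{-c}$.*

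*Proof.* Choose $m_0$ so that $\mathbb E\log\|(g_1\cdots g_{m_0})(t_0)\omega\|\ge2$ for all $\omega$. By continuity, this expectation is at least $1$ throughout a small disc $U$. The exponential moment and Taylor's formula then give $\mathbb E\|(g_1\cdots g_{m_0})(z)\omega\|^{-s}\le1-s/2$ for a small $s>0$. By independence,
$$\mathbb E\|X(z)\omega\|^{-s}\le Ce^{-cm}.\tag{4.1}$$
This proves (a). After shrinking $U$, the same holds for rows, by applying the argument to the transposed matrices.

From here on, matrices are evaluated at $z$ unless we say otherwise. Put $r_i=\|g_i\cdots g_1\omega\|$. In unitary frames whose first vectors are parallel to the $g_i\cdots g_1\omega$, each $g_i$ is upper triangular, with diagonal entries $r_i/r_{i-1}$ and $r_{i-1}/r_i$. Multiplying out,
$$\frac{\|g_m\cdots g_1\|}{r_m}\le1+r_m^{-2}+\sum_{i=1}^m\|g_i\|^2r_{i-1}^{-2}.$$
By (4.1), a small positive moment of the right side is bounded uniformly in $m$. So for $J\geq1$,
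$$\mathbb P\big(\|X\omega\|\le\|X\|/J\big)\le CJ^{-c},\tag{4.2}$$
and likewise for rows.

For (b), take $J=\min(\sqrt{H/8},e^{cm}/3)$, which we may assume is at least $1$. Outside the allowed probability, $\sigma=\|X\|\ge3J$, and both $\|\zeta X\|$ and $\|X\omega\|$ are at least $\sigma/J$. The singular value decomposition then gives
$$|\zeta X\omega|\ge\frac\sigma{4J^2}-\frac1\sigma\ge\frac\sigma{8J^2}\ge\frac\sigma H .$$

For (c), take $J=H^{1/5}$. We may assume $2\le J$ and $m\le J$. Except with probability $CmJ^{-c}$, all $\|g_i\|$ and $\|g_i'\|$ are at most $J$ on a fixed neighborhood of $U$. Write $X_I$ for the product over an interval $I$. For $i\le b$, apply (4.2) to $X_{[1,i)}$, with $\omega$ the direction of the longest image of a unit vector under the independent matrix $X_{[i,b]}$. Except with total probability $Cm^2J^{-c}$, we get
$$\|X_{[1,i)}\|\,\|X_{(i,b]}\|\le J^2\|X_{[1,b]}\|\qquad\text{for all } i\le b .$$
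Now expand $X(t)$ by writing $g_i(t)=g_i(z)+\big(g_i(t)-g_i(z)\big)$. Using the last inequality $q$ times, a term containing $q$ differences has norm at most $(J^3|t-z|)^q\|X(z)\|$. Hence, for $|t-z|\le J^{-5}$,
$$\|X(t)-X(z)\|\le\big((1+J^3|t-z|)^m-1\big)\|X(z)\|\le2J^4|t-z|\,\|X(z)\| .\qquad∎$$

### 4.2. Resonances

We say that a matrix $W$ over $\Lambda$ has an *$(r,H)$-resonance* at $z$ if there is a nonzero complex matrix $D$ with
$$\|W(t)-(t-z)D\|\le\big(r+H|t-z|^2\big)\|D\|\qquad\text{for }|t-z|\le1/H .$$
This property persists if $r$ or $H$ is increased. We first show that resonances exist.

**Lemma 4.3.** *There are $L,R_1\in\Gamma^+$, a point $z_0$ in the interior of $U$, and $\theta<1$, such that for all large $j$ the matrix $L^jR_1L^j$ has a $(C\theta^j,Cj)$-resonance at $z_0$.*

*Proof.* Let $R$ be as in Definition 2.1. Since $\Gamma^+(t_0)$ is unbounded, it contains a sequence $\gamma_i$ with $\|\gamma_i\|\to\infty$ and with $\gamma_i/\|\gamma_i\|$ converging to a matrix $\pi$ of rank one. By Zariski density, there are $a,b\in\Gamma^+(t_0)$ for which the image and kernel of $a\pi b$ differ from each other and from the eigenlines of $R(t_0)$. For large $i$, the element $a\gamma_ib$ is then $L(t_0)$ for some $L\in\Gamma^+$, is loxodromic, and shares no eigenline with $R(t_0)$.

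Near $t_0$, take holomorphic spectral decompositions
$$L=\lambda E_++\lambda^{-1}E_-,\qquad R=\kappa F_++\kappa^{-1}F_- .$$
Here $|\lambda|>1$, $|\kappa(t_0)|=1$ and $\kappa'(t_0)\ne0$. The numbers $a_\pm=\operatorname{tr}(E_+F_\pm)(t_0)$ are nonzero.

Put $f_i=\operatorname{tr}(E_+R^i)$ and $\beta=\kappa'(t_0)/\kappa(t_0)$. Along a sequence $i\to\infty$ with $\kappa(t_0)^i\to1$, the functions $f_i(t_0+\zeta/i)$ converge locally uniformly to $a_+e^{\beta\zeta}+a_-e^{-\beta\zeta}$. This limit has simple zeros. By Hurwitz's theorem, some $f_i$ has a simple zero $z_0$ as close to $t_0$ as we like.

Take $R_1=R^i$. As $E_+R_1E_+=f_iE_+$, there is $\theta<1$ such that, uniformly near $z_0$,
$$L^jR_1L^j=\lambda^{2j}\big(f_iE_++O(\theta^j)\big).$$
For $|t-z_0|\le1/j$, we have $\lambda(t)^{2j}=\lambda(z_0)^{2j}(1+O(j|t-z_0|))$. The claim follows with $D=\lambda(z_0)^{2j}f_i'(z_0)E_+(z_0)$. ∎

Next we show that surrounding a resonant word by random letters usually makes the resonance sharper.

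**Lemma 4.4.** *Suppose that a fixed matrix $W$ has an $(r,H)$-resonance at $z\in U$, with $H\ge C$ and $r\le H^{-5}$. Let $X$ and $Y$ be independent random products whose lengths lie between $m$ and $M$. Except with probability $CM^2H^{-c}+Ce^{-cm}$:*

*(a) $\eta XWY\xi$ has exactly one zero $z'$ in $|t-z|\le H^{-3}$, and $|z'-z|\le rH^2$;*

*(b) $XWY$ has an $(e^{-cm},H^3)$-resonance at $z'$.*

*Proof.* Rescale $W$ so that $\|D\|=1$. Put $x=\|X(z)\|$ and $y=\|Y(z)\|$, and let $\beta$ be the value of $\eta XDY\xi$ at $z$. The vectors $\eta$ and $\xi$ have norms bounded above and below on $U$. Apply Lemma 4.2(b) to $Y$, and then to $X$ conditionally on $Y$, each time with a constant multiple of $\sqrt H$. This lets us assume $|\beta|\ge xy/H$. We may also assume that $x,y\ge e^{cm}$, and that Lemma 4.2(c) holds for $X$ and $Y$.

Put $W_1=XWY$ and $D_1=X(z)DY(z)$. For $\tau=|t-z|\le1/H$, we then have
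$$\|W_1(t)-(t-z)D_1\|\le Cxy(r+H\tau^2),\tag{4.3}$$
and consequently
$$|(\eta W_1\xi)(t)-\beta(t-z)|\le CH|\beta|(r+H\tau^2).$$
For $rH^2\le\tau\le H^{-3}$, the right side is less than $|\beta|\tau$. Rouché's theorem proves (a).

For (b), the lower bound on $\beta$ gives $\|\eta X\|\ge x/(CH)$ and $\|Y\xi\|\ge y/(CH)$ at $z$. By Lemma 4.2(c), these bounds also hold at $z'$. Now evaluate everything at $z'$, where $\|W\|\le CrH^2$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto the lines spanned by $Y\xi$ and $(\eta X)^*$. Since $X$ and $Y$ have determinant one,
$$\|(I-\Pi)Y\|=\frac{\|\xi\|}{\|Y\xi\|},\qquad\|X(I-\Pi')\|=\frac{\|\eta\|}{\|\eta X\|}.$$
The equation $\eta XWY\xi=0$ says that $\Pi'W\Pi=0$. Hence $W_1=X(I-\Pi')WY+X\Pi'W(I-\Pi)Y$, and
$$\|W_1(z')\|\le CrH^3\Big(\frac yx+\frac xy\Big)\le CH^{-2}xy\,e^{-2cm}.$$

Cauchy's estimate applied to (4.3) on the circle $\tau=H^{-3}$ gives $\|W_1'(z)-D_1\|\le CxyH^{-2}$. Using instead the circle $\tau=1/H$ gives $\|W_1''\|\le CxyH$ for $\tau\le1/(2H)$. As $\|D_1\|\ge xy/(CH)$, the matrix $D'=W_1'(z')$ also has norm at least $xy/(CH)$. Taylor's formula at $z'$ now yields
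$$\|W_1(t)-(t-z')D'\|\le\big(CH^{-1}e^{-2cm}+CH^2|t-z'|^2\big)\|D'\|$$
for $|t-z'|\le H^{-3}$. This proves (b). ∎

### 4.3. From resonances to roots

*Proof of Proposition 4.1.* We apply Lemma 4.4 at three successive scales, taking $n$ large throughout.

*Step 1: many short blocks are resonant.* Take $j=\lfloor b\log n\rfloor$, with $b>0$ so small that a fixed word spelling $L^jR_1L^j$ has probability at least $n^{-0.01}$. By Lemma 4.3, this word has an $(H_1^{-5},H_1)$-resonance at $z_0$, where $H_1=n^{b'}$ for some $b'>0$. Put $m=\lfloor n^a\rfloor$, with $0<a<0.01$ so small that $m^2H_1^{-c}\to0$. Put $H=e^{\sqrt m}$.

Divide the middle half of $g_1\cdots g_n$ into disjoint blocks, each $2m$ letters longer than the fixed word. Call a block *resonant* if its product has an $(H^{-10},H)$-resonance at a point within $1/H_1$ of $z_0$. For each resonant block, choose such a point, depending only on that block.

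Suppose that the center of a block is the fixed word. By Lemma 4.4(b), with conditional probability at least $1/2$ the block has an $(e^{-cm},H_1^3)$-resonance near $z_0$, and so is resonant. There are at least $n^{0.99}$ independent blocks. By Chernoff's inequality, at least $k$ of them are resonant with overwhelming probability.

*Step 2: the core is resonant at $k$ separate points.* Condition on one block, and suppose it is resonant at $y$. The parts of the core before and after it have lengths between $n/5$ and $n$. By Lemma 4.4, with overwhelming probability the product of the core has an $(e^{-cn},H^3)$-resonance at a point within $H^{-8}$ of $y$.

Let $W$ be the product of any other block. By Lemma 4.2(c), with overwhelming probability $\|W(t)\|$ varies by at most a factor of $3$ on $|t-y|\le1/(2H)$. If this other block is resonant at $y'$, then
$$\|W(y')\|\le H^{-10}\|D\|,\qquad\|W(t)\|\ge\tfrac12H^{-2}\|D\|\quad\text{for }|t-y'|=H^{-2}.$$
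This forces $|y-y'|\ge1/(4H)$.

Take a union bound over all blocks and pairs of blocks. With overwhelming probability, the core has $(e^{-cn},H^3)$-resonances at $k$ points $z_i$ near $z_0$, with mutual distances at least $1/(5H)$. These points depend only on the core.

*Step 3: adding the two ends.* Condition on the core, and apply Lemma 4.4(a) at each $z_i$, with $H^3$ in place of $H$. With overwhelming probability, $P_n$ has exactly one root within $H^{-9}$ of each $z_i$, and that root is within $e^{-cn}H^6$ of $z_i$. Since $\log H\le n^{0.005}$, the proposition follows. ∎

## 5. Irreducibility of matrix coefficients

We now combine the two previous sections.

*Proof of Theorem 1.3.* Let $Y$ be the product of the last $\lfloor n^{1/10}\rfloor$ letters, and let $(F,G)$ be $\eta$ times the product of all the earlier letters. Then $(F,G)$ is unimodular, and $P_n=(F,G)\,Y\xi$. Set
$$h=n^{1/10},\qquad d_0=n^{1/4},\qquad m=C_1n,\qquad \ell=C_1n^{1/10},$$
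where $C_1\geq c_0$ is a large constant. Each of the following holds with overwhelming probability.

1. $\operatorname{size}(P_n)\le m$ and $\operatorname{size}(Y\xi)\le\ell$.
2. The conclusion of Proposition 4.1 holds. In particular, $P_n\ne0$, and $P_n$ has a root outside $\mathcal E$.
3. No root of $P_n$ outside $\mathcal E$ has both degree less than $d_0$ and height at most $h$.

The first follows from the exponential moment and Chernoff's inequality. For the third, the minimal polynomial of such a number has coefficients of absolute value at most $2^{d_0}e^{hd_0}$. So there are at most $\exp(Chd_0^2)=\exp(Cn^{0.6})$ candidates. By Lemma 2.2, each is a root of $P_n$ with probability at most $Ce^{-cn}$.

Condition on all letters before those of $Y$. This fixes $(F,G)$ and the points $z_i$. Call a choice of the remaining letters *bad* if (1)–(3) hold and all roots of $P_n$ have height at most $h$, but the roots outside $\mathcal E$ are not a single Galois orbit of simple roots.

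The set $\mathcal E$ is finite and Galois invariant, so its points have degree less than $d_0$ for large $n$. For a bad choice, (3) then shows that the roots outside $\mathcal E$ are exactly the roots of degree at least $d_0$. The corresponding polynomial $Q$ of Theorem 3.1 is therefore reducible.

Take one bad choice for each point $[Y\xi]\in\mathbb P^1(\mathbb Q(t))$ that comes from a bad choice. We apply Theorem 3.1 to these, with $r=e^{-c_0n}$ and $T=c_0n/2$. Its first two hypotheses hold by construction, and $d_0>4\ell$. The third holds for large $n$ because
$$\sqrt k\,T\ge cn^{1.48},\qquad h\ell m\le Cn^{1.2},\qquad d_0kT\ge cn^{2.22},\qquad h\ell m^2\le Cn^{2.2}.$$
So the bad choices give at most $Cn^{11}$ points $[Y\xi]$. By Lemma 2.2 at $t_0$, each point has probability at most $C\exp(-cn^{1/10})$. Thus a bad choice has probability at most $Cn^{11}\exp(-cn^{1/10})$, which proves the theorem. ∎

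## 6. Knots, tridiagonal matrices and Burau matrices

### 6.1. Plat closures of random braids

Let $w_n$ be as in Theorem 1.1. Its image in $\mathrm{PSL}_2(\mathbb Z)/\mathbb F\cong\mathrm{Sym}_3$ is an irreducible finite Markov chain. The increments $h_1,h_2,\dots\in\mathbb F$ between successive visits of $\bar w_n$ to $\mathbb F$ are therefore independent and identically distributed. The return times, and hence the word lengths $|h_i|$, have exponential tails.

The possible values of $h_1$ generate $\mathbb F$ as a group. To see this, choose for each coset $\mathfrak c$ two words in the support of the walk: a word $r_{\mathfrak c}$ leading from $\mathbb F$ to $\mathfrak c$, and a word $s_{\mathfrak c}$ leading back. Each Schreier generator of $\mathbb F$ has the form
$$r_{\mathfrak c}\,g\,r_{\mathfrak cg}^{-1}=(r_{\mathfrak c}\,g\,s_{\mathfrak cg})(r_{\mathfrak cg}s_{\mathfrak cg})^{-1},$$
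and both factors in parentheses are products of possible increments.

Fix one of the two elements $\gamma$ of Lemma 2.3, and put $f_i=\gamma^{-1}h_i\gamma$.

**Lemma 6.1.** *The law of $\varphi(f_i)$ is admissible, with $\mathcal E=\{1\}$. With overwhelming probability, all exponents in the reduced word for $f_1\cdots f_n$ have absolute value at most $n^{1/20}$.*

*Proof.* The group $\Gamma$ is $\varphi(\mathbb F)$, and the moment condition follows from the tail bound. The group $\Gamma(1)$ is trivial. For $t\ne1$, the group $\Gamma(t)$ contains two parabolics with different fixed points, and so is non-elementary.

All traces equal $2$ at $t=1$, while $\Gamma^+(-1)$ is Zariski dense. So some $R\in\Gamma^+$ has nonconstant trace. A nonconstant Laurent polynomial omits at most one value on $\mathbb C^\times$, so a suitable $t_0$ exists.

For the second claim, put $\lambda=n^{1/60}$. With overwhelming probability, all $|f_i|\le\lambda$. Suppose that the reduced word contains a power of $x$ or $y$ of length more than $\lambda^3$. In the Cayley tree, the walk must come within $\lambda$ of both ends of the corresponding segment. So there are $i<i'$ with $i'-i\ge\lambda^2-2$ and
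$$f_{i+1}\cdots f_{i'}\in b\langle x\rangle b'\ \cup\ b\langle y\rangle b',\qquad\text{where }|b|,|b'|\le\lambda .$$
At $t=-1$, all elements of $b\langle x\rangle b'$ send one particular point of $\mathbb P^1$ to the same image, and likewise for $y$. By Lemma 2.2, the total probability is at most $Cn^29^\lambda e^{-c\lambda^2}$. ∎

*Proof of Theorem 1.1.* Let $\mathcal B$ be the event that $K(w_n)$ is a knot whose Alexander polynomial $\Delta$ is not irreducible. Given $w_n$, there is a word $s$ of length at most $5$ in the support with $\bar w_n\bar s\in\mathbb F$. The next steps of the walk spell $s$ with conditional probability at least $c$. So it suffices to bound the probability that $\mathcal B$ occurs and they do.

In that case $\bar w_n=h_1\cdots h_k\bar s^{-1}$ for some $k\le n+5$. Moreover, $k\ge cn$ outside an event of exponentially small probability. By Lemma 2.3,
$$\Delta=\varphi(f_1\cdots f_k\,v_0)_{11},\qquad v_0=\gamma^{-1}\bar s^{-1}\gamma'^{-1}\in\mathbb F .$$
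There are boundedly many choices for $\gamma$ and $v_0$.

Fix these choices and $k$. By Lemmas 6.1 and 2.3, outside probability $O(\exp(-k^c))$ all roots have height at most $Ck^{1/20}\log k\le k^{1/10}$. Apply Theorem 1.3, with $\eta=(1,0)$ and with $\xi$ the first column of $\varphi(v_0)$. Outside a further probability $O(\exp(-k^c))$, the roots other than $1$ are simple and form one Galois orbit. A knot has $\Delta(1)=\pm1$, so $\Delta$ is then irreducible. Summing over $\gamma$, $v_0$ and $k\ge cn$ completes the proof. ∎

*Proof of Corollary 1.2.* Up to mirror image, every 2-bridge knot with crossing number $n$ is $K(w)$ for a word $w$ of length $n$ in $\sigma_1$ and $\sigma_2^{-1}$. For $n\geq3$, there are at least $c\,2^n$ such knots [ES]. Apply Theorem 1.1 to the uniform measure on $\{\sigma_1,\sigma_2^{-1}\}$.

Now let $K$ be a 2-bridge knot with $\Delta_K$ irreducible, and let $K'$ be topologically concordant to $K$. The Fox–Milnor condition says that $\Delta_K\Delta_{K'}=f(t)f(t^{-1})$ up to a unit. As $\Delta_K$ is symmetric and irreducible, it divides the right side an even number of times, and so it divides $\Delta_{K'}$. Hence $2g(K')\ge\deg\Delta_K=2g(K)$. ∎

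### 6.2. Tridiagonal matrices

*Proof of Theorem 1.4.* The polynomial $\det(t-J_n)$ is the upper left entry of $g_{v_1}\cdots g_{v_n}$, where
$$g_v=\begin{pmatrix}t-v&-1\\1&0\end{pmatrix},\qquad g_vg_{v'}^{-1}=\begin{pmatrix}1&v'-v\\0&1\end{pmatrix},\qquad g_{v'}^{-1}g_v=\begin{pmatrix}1&0\\v-v'&1\end{pmatrix}.$$
These formulas show that $\Gamma$ is finitely generated, and that $\Gamma(t)$ is non-elementary for every $t\in\mathbb C$. The moment hypothesis gives the exponential moment of the size. Taking $R=g_v$ and a nonzero $t_0\in(v-2,v+2)$, we see that the law of $g_{v_1}$ is admissible, with $\mathcal E$ empty.

The roots are algebraic integers whose conjugates have modulus at most $2+\max|v_i|$. So their heights are at most $n^{1/10}$ with overwhelming probability. By Theorem 1.3, the nonzero roots are then simple and Galois conjugate. Finally, the proof of Lemma 2.2 applies unchanged at $\alpha=0$, and shows that $0$ is a root with probability at most $Ce^{-cn}$. ∎

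### 6.3. Burau matrices of positive braids

We end with the matrices studied in [DT].

**Theorem 6.2.** *Let $w_n$ be the random walk driven by the uniform measure on $\{\sigma_1,\sigma_2\}$. With overwhelming probability, each entry of $B_t(w_n)$ is the product of a unit, cyclotomic polynomials from a fixed finite list, and one irreducible polynomial.*

*Proof.* Substitute $t=-u^2$, and consider the matrices $u^{-1}B_{-u^2}(\sigma_i)\in\mathrm{SL}_2(\mathbb Z[u^{\pm1}])$, which have trace $u+u^{-1}$. By [DT, Section 2.4], they generate a non-elementary group when $|t|=1$ and $\operatorname{Re}t<-1/2$. Taking $u_0=e^{i\pi/12}$ shows that the measure is admissible.

The same section shows that the two matrices have a common eigenline only when $t^2+t+1=0$. At any other point of $\mathcal E$, the group is finite or some generator interchanges two points of $\mathbb P^1$. In both cases a generator has finite order. So $\mathcal E$ consists of roots of unity.

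Up to units, the nonzero entries of $B_{-q}(w)$ are numerators and denominators of $q$-deformed rational numbers. These are monic integer polynomials whose roots satisfy $|q|\le3+2\sqrt2$ [MOV]. So all roots have bounded height, and Theorem 1.3 applies. The non-exceptional roots in $u$ are simple and Galois conjugate, and hence so are the corresponding roots $t=-u^2$. ∎
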